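# Sub-Riemannian spheres and nilpotent limit shapes from an o-minimal perspective

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spheres of real-analytic sub-Riemannian structures need not be subanalytic. This leads to the question whether some larger o-minimal structure contains them. We show that none does. There is a seven-dimensional Carnot group of step three whose unit sphere defines the integers over the real field. A rational arc crosses this sphere infinitely often, and no smooth change of coordinates makes it o-minimal. Step three is the smallest possible. The integers are also definable from the germ of the distance of a generic distribution of large corank.

We then treat arbitrary norms, in free nilpotent groups of step at least five (seven in rank two). In particular, no limit shape of a word metric on such a group is semialgebraic, or definable in any o-minimal structure. The proofs express the squared defect in a differential equation through the signature of a path. The endpoint and the length of the path then force it to oscillate at a prescribed frequency.

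**Keywords:** sub-Riemannian spheres; Carnot groups; o-minimal structures; path signatures; limit shapes of nilpotent groups

**MSC (2020):** 53C17; 03C64; 20F69; 60L10

## 1 Introduction

Carnot–Carathéodory distances occur in optimal control, in the analysis of hypoelliptic operators and as scaling limits of word metrics. Their spheres are usually singular and can rarely be computed. When the data are real analytic, one may still hope that the spheres are *tame*, meaning definable in an o-minimal structure. Stratifications, triangulations and uniform finiteness theorems would then follow without any computation, see [9].

For *sub-Riemannian* distances the first candidate is the class of subanalytic sets. Small spheres are subanalytic in the absence of abnormal minimizers [1], for distributions of step two [4], and for generic distributions of rank at least three [3]. However, the sphere of the flat Martinet structure is not subanalytic [2]. Moreover, Agrachev and Gauthier [3] showed that the germ of the distance at its base point is generically not subanalytic in rank $d$ and dimension $n\ge N_d-1$. Here
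$$N_d:=\frac{d(d+1)(2d+1)}6$$
is the dimension of the free nilpotent group of rank $d$ and step three.

These negative results do not exclude tameness. The obstruction in the Martinet case is an exponentially small term, and the log-exp category, which is o-minimal, allows such terms. Bonnard and Trélat [6] studied Martinet spheres in this category and discussed which functions are needed in more general cases. To our knowledge it has remained open whether analytic sub-Riemannian spheres are always definable in *some* o-minimal structure, even for Carnot groups.

The same question arises for *polyhedral norms*. By Pansu's theorem [16], the corresponding balls are the limit shapes of word metrics on nilpotent groups. Step two was analysed by Stoll [19]. The role of the regularity of these spheres in growth asymptotics is discussed by Breuillard and Le Donne [8].

We answer both questions in the negative. The following statement collects Theorems 3.4, 4.1, 4.5 and 5.1. We say that a set *defines $\mathbb Z$* if $\mathbb Z$ is first-order definable from it over the real field. Such a set belongs to no o-minimal structure.

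**Theorem 1.1.**

1. *There is a sub-Riemannian Carnot group of dimension $7$, rank $3$ and step $3$ whose unit sphere defines $\mathbb Z$.*
2. *Consider a smooth sub-Riemannian manifold of rank $d\ge3$ and dimension $n\ge N_d-d+1$, and a point $p$ with maximal growth vector. In every chart, the distance from $p$, restricted to any neighbourhood of $p$, defines $\mathbb Z$.*
3. *Let $d\ge3$ and $s\ge5$, or $d=2$ and $s\ge7$. For every norm on $\mathbb R^d$, the unit sphere of the free Carnot group of rank $d$ and step $s$ defines $\mathbb Z$.*

*In (1) and (3), no image of the sphere under a $C^\infty$ diffeomorphism is definable in an o-minimal structure.*

The step in (1) is optimal by [4]. For $d\ge3$, part (2) strengthens the conclusion of [3] and enlarges its range of dimensions. We also obtain an undecidability result (Corollary 4.2) and an application to subword densities (Corollary 5.3). We do not decide whether three-dimensional analytic spheres are tame, and we do not address the rectifiability of spheres.

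The mechanism is the following. Consider a thin helix with frequency $\omega\in2\pi\mathbb N$. Its endpoint in a Carnot group is a Laurent polynomial in $\omega$, which can be evaluated at every $\omega>0$. We show that a short path to the resulting point has to solve $\dot w=\mathrm i\omega w$ approximately, while $w$ has to return to its initial value. This is only possible if $\omega$ is close to $2\pi\mathbb N$.

Forcing an equation by the vanishing of the integral of a square is a familiar device for finitely forcible graphons [14] and word limits [11]. Sets of paths defined by equations in the signature are studied in [17]. Reachable sets that are not subanalytic go back to [13]. The passage from a Carnot group to the germ of a distance through the nilpotent approximation follows [3].

Section 2 fixes the setting, and Section 3 gives a general criterion for non-definability. We verify it for sub-Riemannian distances in Section 4 and for arbitrary norms in Section 5. The undecidability proof is in the appendix.

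## 2 Preliminaries

We recall the facts on signatures, Carnot groups and definability that are used below. Throughout, $\mathbb N=\{1,2,\dots\}$.

### 2.1 Signatures and Carnot groups

A *path* is a Lipschitz map $x:[0,L]\to\mathbb R^d$ with $x(0)=0$. Its *signature* up to time $\sigma$ is the collection of iterated integrals
$$\mathbb X^{i_1\cdots i_m}_\sigma:=\int_{0<\sigma_1<\dots<\sigma_m<\sigma}dx^{i_1}(\sigma_1)\cdots dx^{i_m}(\sigma_m),\qquad \mathbb X^\emptyset_\sigma:=1 .$$
A *functional of level $m$* is a linear combination of those with at most $m$ indices. By the shuffle identity [18], the product of functionals of levels $m$ and $m'$ is a functional of level $m+m'$, whose coefficients are bilinear in those of the factors. Integration against a coordinate of $x$ raises the level by one.

A *Carnot group* $G$ of rank $d$ and step $s$ is a simply connected Lie group whose Lie algebra has a grading $V_1\oplus\dots\oplus V_s$ and is generated by $V_1=\mathbb R^d$. We identify $G$ with $\mathbb R^n$ through exponential coordinates, or through coordinates that differ from these by a polynomial automorphism. The dilation $\delta_\lambda$ acts on $V_j$ by $\lambda^j$.

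Each path $x$ has a horizontal lift starting at the identity. We denote its endpoint by $\operatorname{End}(x)$. It is a polynomial function of the signature up to level $s$. In the free Carnot group $F_{d,s}$ it *is* this truncated signature, see [10, Chapter 7].

Given a norm $\|\cdot\|$ on $\mathbb R^d$, the distance from the identity is
$$\rho(g):=\min\Big\{\int_0^L\|\dot x\|\,d\sigma:\ \operatorname{End}(x)=g\Big\}.$$
We use the following standard properties: the minimum is attained, $\rho(\delta_\lambda g)=\lambda\rho(g)$, and $\rho$ is locally Hölder continuous with exponent $1/s$. The unit ball and the unit sphere are $B:=\{\rho\le1\}$ and $S:=\{\rho=1\}=\partial B$. The group is *sub-Riemannian* if the norm is Euclidean.

We say that $G$ *projects onto* a Carnot group $H$ if there is a graded homomorphism $\pi:G\to H$ that restricts to a bijective isometry of the first layers. Then $\pi$ is polynomial, it intertwines the endpoint maps, and $\rho_H\circ\pi\le\rho_G$.

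### 2.2 Definable sets

A set is *definable from* $A\subseteq\mathbb R^n$ if it is obtained from $A$ and semialgebraic sets by finitely many Boolean operations, Cartesian products and coordinate projections. Equivalently, it is described by a first-order formula over $(\mathbb R,+,\cdot,<,A)$ with real parameters. Functions are identified with their graphs.

An expansion of the real field is *o-minimal* if all its definable subsets of $\mathbb R$ have finitely many connected components. Since the dilations are polynomial, each of $\rho$, $B$ and $S$ is definable from each of the others.

## 3 Resonant Carnot groups

This section reduces non-definability to a single inequality. Let $G$ be a Carnot group with a norm on its first layer.

### 3.1 Test families

**Definition 3.1.** A *test family* consists of the paths
$$x_{\omega,r}(\tau):=\tau e_0+r\,p(\omega\tau),\qquad \tau\in[0,1],$$
where $e_0\in\mathbb R^d$ and $p$ is a $2\pi$-periodic, $\mathbb R^d$-valued trigonometric polynomial such that $p(0)=0$ and
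$$\|e_0+\varepsilon p'(\theta)\|\le\sqrt{1+\varepsilon^2}\qquad\text{for all }\varepsilon,\theta\in\mathbb R .$$

**Lemma 3.2.** *For each test family there is a unique $G$-valued map $g(\omega,r)$ with coordinates in $\mathbb R[\omega,\omega^{-1},r]$ such that*
$$g(\omega,r)=\operatorname{End}(x_{\omega,r})\qquad\text{for }\omega\in2\pi\mathbb N,\ r\in\mathbb R.$$
*Every polynomial identity in $\omega$, $r$ and $g(\omega,r)$ that holds on $2\pi\mathbb N\times\mathbb R$ holds for all $\omega\ne0$. In particular, $g(\omega,0)=\exp(e_0)$.*

*Proof.* The ring $\mathbb C[\omega^{\pm1},r,\tau,e^{\pm\mathrm i\omega\tau}]$ contains the coordinates of $\dot x_{\omega,r}$. Integration by parts shows that it is stable under $f\mapsto\int_0^\tau f$. It therefore contains all iterated integrals of $x_{\omega,r}$. Substituting $\tau=1$ and $e^{\mathrm i\omega\tau}=1$ gives $g$.

The remaining assertions, and the fact that the coefficients are real, follow because a Laurent polynomial that vanishes on $2\pi\mathbb N\times\mathbb R$ is zero. ∎

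From now on the parameters satisfy
$$\omega\ge1,\qquad r>0,\qquad \varepsilon:=\omega r\le1 .\tag{3.1}$$
Using the test path as a competitor, we get
$$\rho(g(\omega,r))\le\sqrt{1+\varepsilon^2}\le1+\frac{\varepsilon^2}2-\frac{\varepsilon^4}{16}\qquad\text{for }\omega\in2\pi\mathbb N.\tag{3.2}$$
The next definition asks for an approximate converse.

**Definition 3.3.** The group $G$ is *resonant* if there are a test family and constants $C,k\ge1$ such that, under (3.1),
$$\rho(g(\omega,r))\le1+\frac{\varepsilon^2}2\quad\Longrightarrow\quad|e^{\mathrm i\omega}-1|\le C\omega^kr.\tag{3.3}$$

If $G$ projects onto a resonant group $H$, then $G$ is resonant. Indeed, for the same test family Lemma 3.2 gives $\pi\circ g_G=g_H$, and $\pi$ does not increase $\rho$.

### 3.2 From resonance to non-definability

**Theorem 3.4.** *Let $G$ be resonant.*

1. *The sphere $S$ defines $\mathbb Z$.*
2. *There is a rational arc $\gamma:[0,1]\to G$ with $\gamma(0)=\exp(e_0)\in S$ that passes infinitely often between the interior and the exterior of $B$.*
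3. *Let $\Phi$ be a $C^\infty$ diffeomorphism from a neighbourhood $U$ of $\exp(e_0)$ onto an open subset of $\mathbb R^n$. Then $\Phi(S\cap U)$ is not definable in any o-minimal structure.*

*Proof.* (1) By (3.2), and by letting $r\to0$ in (3.3),
$$2\pi\mathbb N=\Big\{\omega\ge1:\ \rho(g(\omega,r))\le1+\tfrac12\omega^2r^2\ \text{ for all }r\in(0,1/\omega]\Big\}.$$
The right-hand side is definable from $S$.

(2) Choose an integer $K>k$ that exceeds all powers of $\omega$ occurring in $g$. Put $\omega=1/u$ and $r=u^K$, so that $\varepsilon=u^{K-1}$. As $g(\omega,0)$ is constant, $g(1/u,u^K)$ is a polynomial in $u$ with value $\exp(e_0)$ at $0$. Set
$$\ell:=1+\frac{\varepsilon^2}2-\frac{\varepsilon^4}{32}\in[1,\tfrac32],\qquad\gamma(u):=\delta_{1/\ell}\,g(1/u,u^K),\qquad u_j:=\frac1{\pi j}.$$
For even $j$, inequality (3.2) applies. For large odd $j$, the conclusion of (3.3) fails because $Cu_j^{K-k}<2$. Hence, for large $j$ and $\varepsilon_j:=u_j^{K-1}$,
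$$\rho(\gamma(u_j))\le1-\frac{\varepsilon_j^4}{48}\quad(j\text{ even}),\qquad\rho(\gamma(u_j))\ge1+\frac{\varepsilon_j^4}{48}\quad(j\text{ odd}).\tag{3.4}$$
By continuity, $\gamma(0)\in S$.

(3) Let $P$ be the Taylor polynomial of $\Phi\circ\gamma$ at $0$ of order $N>4s(K-1)$. For small $u$ the arc $\tilde\gamma:=\Phi^{-1}\circ P$ is defined, and $\tilde\gamma(u)-\gamma(u)=O(u^N)$. The Hölder continuity of $\rho$ yields
$$\rho(\tilde\gamma(u))-\rho(\gamma(u))=O(u^{N/s})=o(\varepsilon^4).$$
By (3.4), the numbers $\rho(\tilde\gamma(u_j))-1$ are eventually nonzero and alternate in sign. Thus, for large $j$, the set $\{u:P(u)\in\Phi(S\cap U)\}$ omits $u_j$ and meets $(u_{j+1},u_j)$. This set has infinitely many components and is definable from $\Phi(S\cap U)$. ∎

## 4 Sub-Riemannian distances

For a Euclidean norm, the length of a nearly straight path controls its transversal energy. This allows us to verify (3.3) already in step three.

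### 4.1 A group of step three

For $d\ge3$, let $\mathbb G_d$ be the set of points
$$(t,y,z,a,q)\in\mathbb R\times\mathbb R^{d-1}\times\mathbb R^{d-1}\times\mathbb R\times\mathbb R,$$
where the product with $(t',y',z',a',q')$ is
$$\big(t+t',\ y+y',\ z+z'+t'y,\ a+a'+y_1y_2'-y_2y_1',\ q+q'+2\langle y,z'\rangle+t'|y|^2\big).$$
We declare the following left-invariant vector fields orthonormal:
$$X_0=\partial_t+\sum_jy_j\partial_{z_j}+|y|^2\partial_q,\quad X_1=\partial_{y_1}-y_2\partial_a,\quad X_2=\partial_{y_2}+y_1\partial_a,\quad X_j=\partial_{y_j}\ (j\ge3).$$
For $j\ge1$ they satisfy
$$[X_j,X_0]=\partial_{z_j}+2y_j\partial_q,\qquad[X_1,X_2]=2\partial_a,\qquad[X_j,[X_j,X_0]]=2\partial_q .$$
Thus $\mathbb G_d$ is a Carnot group of step three with layers of dimensions $d,d,1$. In particular, $\mathbb G_3$ has dimension seven. The horizontal lift of a path $x=(t,y)$ is given by
$$dz=y\,dt,\qquad da=y_1\,dy_2-y_2\,dy_1,\qquad dq=|y|^2dt .$$

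**Theorem 4.1.** *The group $\mathbb G_d$ is resonant, with $C=k=3$.*

*Proof.* Take the helices $t=\tau$, $y_1+\mathrm iy_2=r(e^{\mathrm i\omega\tau}-1)$, with all other components zero. They form a test family. Let $e_1$ be the first basis vector of $\mathbb R^{d-1}$. Direct integration gives
$$g(\omega,r)=(1,\ 0,\ -re_1,\ \omega r^2,\ 2r^2).\tag{4.1}$$

Assume (3.1). Let $(t,y):[0,L]\to\mathbb R^d$ be a path with endpoint (4.1), parametrized by arc length, with $L\le1+\varepsilon^2/2$. Then $1\le L\le3/2$. Since $\dot t^2+|\dot y|^2=1$ and $t(L)=1$,
$$\int_0^L(1-\dot t)\,d\sigma=L-1\le\frac{\varepsilon^2}2,\qquad\int_0^L|\dot y|^2d\sigma\le2\int_0^L(1-\dot t)\,d\sigma\le\varepsilon^2.\tag{4.2}$$
Put $v:=y+re_1$ and $w:=v_1+\mathrm iv_2$. The endpoint (4.1) determines the quantities
$$w(0)=w(L)=r,\qquad\int|v|^2dt=q+2rz_1+r^2=r^2,\qquad\int\operatorname{Im}(\bar w\,dw)=a+ry_2(L)=\omega r^2.\tag{4.3}$$
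By (4.2) and the Cauchy–Schwarz inequality, $|v|\le r+\sqrt L\,\varepsilon$. As $r\le\varepsilon$, this gives $|v|^2\le5\varepsilon^2$. Since $1-\dot t\ge0$, it follows that
$$\int_0^L|w|^2d\sigma\le\int|v|^2dt+\int_0^L|v|^2(1-\dot t)\,d\sigma\le r^2+\tfrac52\varepsilon^4.\tag{4.4}$$
Combining (4.2)–(4.4), we obtain
$$\begin{aligned}\int_0^L|\dot w-\mathrm i\omega w|^2d\sigma&=\int_0^L|\dot w|^2d\sigma-2\omega\int\operatorname{Im}(\bar w\,dw)+\omega^2\int_0^L|w|^2d\sigma\\&\le\varepsilon^2-2\varepsilon^2+\varepsilon^2+\tfrac52\omega^2\varepsilon^4=\tfrac52\omega^2\varepsilon^4 .\end{aligned}$$
The derivative of $e^{-\mathrm i\omega\sigma}w(\sigma)$ has modulus $|\dot w-\mathrm i\omega w|$. Hence
$$r\,|e^{-\mathrm i\omega L}-1|\le\sqrt{\tfrac52L}\;\omega\varepsilon^2\le2\omega^3r^2 .$$
Finally, $|e^{\mathrm i\omega L}-e^{\mathrm i\omega}|\le\omega(L-1)\le\omega^3r^2/2\le\omega^3r$. Therefore $|e^{\mathrm i\omega}-1|\le3\omega^3r$. ∎

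The explicit constants have an algorithmic consequence, proved in Appendix A.

**Corollary 4.2.** *Let $B\subset\mathbb R^7$ be the unit ball of $\mathbb G_3$. No algorithm decides, given $m$ and a semialgebraic set $A\subseteq(\mathbb R^7)^m$ defined over $\mathbb Q$, whether $A$ meets $B^m$.*

**Remark 4.3.**

1. By [4], small spheres of an analytic sub-Riemannian structure of step two are subanalytic. After a dilation, the unit sphere of every sub-Riemannian Carnot group of step at most two is a compact subanalytic set. It is thus definable in the o-minimal structure $\mathbb R_{\mathrm{an}}$, so step three cannot be lowered.
2. The dilations identify the sphere of $\mathbb G_3$ with a Euclidean sphere up to homeomorphism. Theorem 3.4(3) shows that no smooth change of coordinates can do the same for any tame set.

### 4.2 Generic distributions

We first show that every Carnot group with few relations up to step three is resonant. The second and third layers of $F_{d,3}$ have dimensions $\binom d2$ and $(d^3-d)/3$.

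**Proposition 4.4.** *Let $G$ be a sub-Riemannian Carnot group of rank $d\ge3$ such that*
$$\dim V_2=\binom d2,\qquad\dim V_3>\frac{d^3-d}3-d .$$
*Then $G$ projects onto $\mathbb G_d$. In particular, $G$ is resonant.*

*Proof.* After dividing by the layers of degree at least four, we may assume that $G=F_{d,3}/\exp R$. Here $R$ is a subspace of the third layer with $\dim R<d$.

Let $e\in\mathbb R^d$ be a unit vector. Complete it to an orthonormal basis and write $x=(t,y)$ with $t=\langle e,x\rangle$. This defines a projection $\pi_e:F_{d,3}\to\mathbb G_d$.

For $\xi$ in the third layer, choose a path $x$ with endpoint $\exp\xi$. This path is closed. All coordinates of $\pi_e(\exp\xi)$ vanish, except possibly
$$q=\int\big(|x|^2-\langle e,x\rangle^2\big)\,d\langle e,x\rangle=\Big\langle e,\int|x|^2dx\Big\rangle .$$
The last expression is linear in $e$. Letting $\xi$ run through a basis of $R$, we get fewer than $d$ linear conditions on $e$, so some unit vector satisfies all of them. For this vector, $\pi_e$ factors through $G$. ∎

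Let now $M$ be a smooth sub-Riemannian manifold with bracket generating distribution $\mathcal D$ of rank $d$. Write $\mathcal D^j_p$ for the span at $p$ of the brackets of length at most $j$. The point $p$ is *regular* if the dimensions of these spaces are constant near $p$.

We use the following facts about a regular point, see [5] and [12, Chapter 2].

* Any chart around $p$ is turned into a system of privileged coordinates by a polynomial automorphism of $\mathbb R^n$.
* In these coordinates, with the associated dilations $\delta_\lambda$,
$$\lim_{\lambda\downarrow0}\lambda^{-1}\operatorname{dist}(p,\delta_\lambda x)=\hat\rho(x),\qquad x\in\mathbb R^n.\tag{4.5}$$
* Up to a polynomial automorphism, $\hat\rho$ is the distance from the identity in the sub-Riemannian Carnot group with layers $\mathcal D^j_p/\mathcal D^{j-1}_p$.

**Theorem 4.5.** *Let $d\ge3$, and let $p$ be a regular point with*
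$$\dim\mathcal D_p^2=\frac{d(d+1)}2,\qquad\dim\mathcal D^3_p\ge N_d-d+1 .$$
*Then, in every chart, the restriction of $\operatorname{dist}(p,\cdot)$ to any neighbourhood of $p$ defines $\mathbb Z$.*

*Proof.* The limit in (4.5) is expressed by a first-order formula and involves only points arbitrarily close to $p$. All changes of coordinates involved are polynomial. Hence $\hat\rho$ is definable from the given restriction. By Proposition 4.4 and Theorem 3.4, $\hat\rho$ defines $\mathbb Z$. ∎

A point with maximal growth vector is regular and satisfies $\dim\mathcal D_p^3=\min(n,N_d)$. If $n\ge N_d-d+1$, it also satisfies the condition on $\mathcal D_p^2$. This proves Theorem 1.1(2). In rank three the result applies in every dimension $n\ge12$.

## 5 Arbitrary norms and limit shapes

For a general norm the energy estimate in (4.2) is not available. We replace the differential equation by its integrated form, whose squared defect is a functional of the signature alone.

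### 5.1 The free case

**Theorem 5.1.** *Let $d\ge3$ and $s\ge5$, or $d=2$ and $s\ge7$. Then $F_{d,s}$ is resonant for every norm on $\mathbb R^d$.*

*Proof.* *Step 1: coordinates.* Let $|\cdot|$ be the smallest multiple of the standard Euclidean norm such that $\|\cdot\|\le|\cdot|$, and let $\langle\cdot,\cdot\rangle$ be its scalar product. Choose $e_0$ with $\|e_0\|=|e_0|=1$, and $\kappa\ge1$ with $|\cdot|\le\kappa\|\cdot\|$.

There is a linear form $\varphi\le\|\cdot\|$ with $\varphi(e_0)=1$. Since also $\varphi\le|\cdot|$, it equals $\langle e_0,\cdot\rangle$. Thus
$$|\langle e_0,v\rangle|\le\|v\|\le|v|\le\kappa\|v\|,\qquad v\in\mathbb R^d.\tag{5.1}$$
Complete $e_0$ to an orthonormal basis. For a path $x$, put $t:=\langle e_0,x\rangle$ and $y_j:=\langle e_j,x\rangle$.

*Step 2: the functionals.* We define a test family and a complex functional $w$ as follows.

* If $d\ge3$, let $p(\theta):=(\cos\theta-1)e_1+\sin\theta\,e_2$ and $w:=r+y_1+\mathrm iy_2$.
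* If $d=2$, let $p(\theta):=\sin\theta\,e_1$ and $w:=y_1+\mathrm i\big(\omega\int_0^\cdot y_1\,dt-r\big)$.

The condition in Definition 3.1 follows from (5.1). In both cases $|w(0)|=r$, and $w=w(0)e^{\mathrm i\omega t}$ along the test path. Set
$$Q:=w-w(0)-\mathrm i\omega\int_0^\cdot w\,dt .$$
This functional has level two if $d\ge3$ and level three if $d=2$. By the shuffle identity, $\int|Q|^2dt$ is a functional of level five or seven, respectively. Its coefficients are polynomials in $\omega$ and $r$.

For a path on $[0,L]$, the three equations
$$t(L)=1,\qquad w(L)=w(0),\qquad\int|Q|^2dt=0\tag{5.2}$$
are therefore polynomial equations in $\omega$, $r$ and its endpoint in $F_{d,s}$. The test path satisfies them for $\omega\in2\pi\mathbb N$. By Lemma 3.2, they hold for every $\omega\ne0$ and *every* path with endpoint $g(\omega,r)$.

*Step 3: the defect is small.* Assume (3.1). Take a path with endpoint $g(\omega,r)$, parametrized so that $\|\dot x\|=1$, with $L\le1+\varepsilon^2/2$. By (5.1) and (5.2),
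$$|\dot t|\le1,\qquad1\le L\le\tfrac32,\qquad\int_0^L(1-\dot t)\,d\sigma\le\frac{\varepsilon^2}2 .$$
In both cases $|\dot w|\le\frac52\kappa\omega$, and consequently $|w|\le5\kappa\omega$. Hence $|\dot Q|\le\Lambda:=8\kappa\omega^2$.

Let $m:=\max|Q|$. Since $Q(0)=0$, we have $|Q|\ge m/2$ on an interval of length $m/(2\Lambda)$. The last equation in (5.2) now gives
$$\frac{m^3}{8\Lambda}\le\int_0^L|Q|^2d\sigma=\int_0^L|Q|^2(1-\dot t)\,d\sigma\le\frac{m^2\varepsilon^2}2 .$$
Thus $m\le32\kappa\omega^2\varepsilon^2$.

*Step 4: the frequency.* By the definition of $Q$ we have $d(w-Q)=\mathrm i\omega w\,dt$, and so
$$d\big(e^{-\mathrm i\omega t}(w-Q)\big)=\mathrm i\omega e^{-\mathrm i\omega t}Q\,dt .$$
Integrating over $[0,L]$ and using (5.2), we find
$$r\,|e^{\mathrm i\omega}-1|\le m+\omega mL\le\tfrac52\omega m.\tag{5.3}$$
Together with Step 3, this yields $|e^{\mathrm i\omega}-1|\le80\kappa\omega^5r$. ∎

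### 5.2 Word metrics and subword densities

Let $\Gamma$ be the discrete free nilpotent group of rank $d$ and class $s$, embedded as a lattice in $F_{d,s}$. Let $A$ be a finite symmetric generating set containing the identity.

By Pansu's theorem [16], see also [7], the sets $\delta_{1/j}(A^j)$ converge in Hausdorff distance as $j\to\infty$. Their limit, the *limit shape*, is the unit ball of $F_{d,s}$ for the norm whose unit ball is the convex hull of the image of $A$ in $\mathbb R^d$. Theorems 5.1 and 3.4 therefore give the following.

**Corollary 5.2.** *Let $d\ge3$ and $s\ge5$, or $d=2$ and $s\ge7$. For every such generating set of $\Gamma$, the limit shape defines $\mathbb Z$. In particular, it is neither semialgebraic nor subanalytic.*

Our last example is combinatorial. The density of a binary word $u$ in a longer word is the probability that a uniformly chosen subsequence of length $|u|$ equals $u$. Let $\mathcal K\subset\mathbb R^{128}$ be the set of limits of the density vectors of the words of length seven, along sequences of words whose lengths tend to infinity.

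By the description of word limits in [11], $\mathcal K$ consists of the vectors $7!\,\mathbb X^{(7)}$. Here $\mathbb X^{(7)}$ is the seventh level of the signature of a planar path with nondecreasing coordinates and $\ell^1$-length one.

**Corollary 5.3.** *There is a rational curve $c:[1,\infty)\to\mathbb R^{128}$ such that $c(\omega)\in\mathcal K$ if and only if $\omega\in2\pi\mathbb N$.*

*Proof.* Apply the proof of Theorem 5.1 to $F_{2,7}$ with the $\ell^1$-norm, taking $e_0=(\frac12,\frac12)$ and $e_1=(\frac12,-\frac12)$. Let $c(\omega)$ be $7!$ times the seventh level of $g(\omega,1/\omega)$. The test paths have nondecreasing coordinates and length one, so $c(\omega)\in\mathcal K$ for $\omega\in2\pi\mathbb N$.

Conversely, suppose that $c(\omega)\in\mathcal K$, and take a path that realizes it. For elements of $F_{2,7}$ with $t=1$, the seventh level determines the lower ones, by shuffling with powers of $t$. Hence the path has endpoint $g(\omega,1/\omega)$. In its $\ell^1$ arc length parametrization, $\dot t=1$. Thus (5.2) forces $Q\equiv0$, and (5.3) gives $e^{\mathrm i\omega}=1$. ∎

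## A Proof of Corollary 4.2

By Matiyasevich's theorem [15], it is undecidable whether a nonconstant polynomial $P\in\mathbb Z[x_1,\dots,x_m]$ has a zero in $\mathbb N^m$. Let $D$ be the degree of $P$ and $H$ the sum of the absolute values of its coefficients.

Write $\Omega:=\omega_0+\dots+\omega_m$. Consider all $(\omega_0,\dots,\omega_m,r)$ such that
$$6\le\omega_0\le7,\qquad\omega_i\ge6,\qquad0<r<\frac1{5DH\,\Omega^{D+3}},\qquad P\Big(\frac{\omega_1}{\omega_0},\dots,\frac{\omega_m}{\omega_0}\Big)=0 .$$
With $g$ as in (4.1), let $A_P\subseteq(\mathbb R^7)^{m+1}$ be the set of the corresponding tuples
$$\Big(\delta_{1/(1+\omega_i^2r^2/2)}\,g(\omega_i,r)\Big)_{i=0}^m .$$
Quantifier elimination computes from $P$ a semialgebraic description of $A_P$ over $\mathbb Q$. We claim that $A_P$ meets $B^{m+1}$ if and only if $P$ has a zero in $\mathbb N^m$.

If $P(n_1,\dots,n_m)=0$, take $\omega_0=2\pi$, $\omega_i=2\pi n_i$ and $r$ small, and apply (3.2).

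Conversely, suppose that a point of $A_P$ lies in $B^{m+1}$. By Theorem 4.1 there are integers $n_i$ with
$$|\omega_i-2\pi n_i|\le\tfrac\pi2\,|e^{\mathrm i\omega_i}-1|\le5\Omega^3r<1 .$$
Then $n_0=1$ and $1\le n_i\le\Omega-1$. It follows that
$$\Big|\frac{\omega_i}{\omega_0}-n_i\Big|\le\frac{(1+n_i)\,5\Omega^3r}6\le\Omega^4r .$$
On $[0,\Omega]^m$, the polynomial $P$ is Lipschitz for the maximum norm with constant $DH\Omega^{D-1}$. Hence $|P(n_1,\dots,n_m)|\le DH\Omega^{D+3}r<1$, and this integer is zero. ∎
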